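\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\fa{{\mathfrak a}}
\def\fb{{\mathfrak b}}
\def\J{{\mathcal J}}
\let\al\alpha
\let\la\lambda
\let\om\omega
\let\der\partial
\let\mc\mathcal
\let\geq\geqslant
\let\leq\leqslant

\begin{document}

\title[$F$-thresholds as rational functions of $p$]
{$F$-thresholds as rational functions\\ of the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{$F$-pure threshold, $F$-jumping number, Cartier operator, Bernstein--Sato polynomial, monodromy, reduction modulo $p$}
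\subjclass[2020]{13A35 (14F10, 14F18, 32S40)}

\begin{abstract}
We prove that the $F$-pure thresholds of all polynomials of bounded degree in $n$ variables, in all characteristics $p$, are the values at $p$ of finitely many rational functions. For an isolated singularity whose monodromy eigenvalues are simple and different from $1$, we show that for large $p$ the function is determined by a residue class of $p$. These results respond to a problem of Musta\c{t}\u{a}, Takagi, and Watanabe.
\end{abstract}

\maketitle

{\small\tableofcontents\par}

\section{Introduction}

In 2004 Takagi and Watanabe introduced the $F$-pure threshold \cite{TW}. Let $f\in\Z[x_1,\dots,x_n]$ be a nonzero polynomial with $f(0)=0$, and let $f_p$ be its reduction modulo a large prime $p$. The threshold of $f_p$ at the origin is
\begin{equation}\label{fpt}
c(f_p)=\lim_{e\to\infty}\frac{\nu(p^e)}{p^e}\,,\qquad
\nu(p^e)=\max\big\{a\ \big|\ f_p^a\notin(x_1^{p^e},\dots,x_n^{p^e})\big\}.
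\end{equation}
It is a rational number \cite{BMS}, and it tends to the log canonical threshold $\operatorname{lct}(f)$ as $p\to\infty$, see \cite{HY, MTW}. For the cusp $f=x^2+y^3$ one has
\begin{equation}\label{cusp}
c(f_p)=\frac56\ \text{ if }\ p\equiv1\ (\operatorname{mod}6),\qquad
c(f_p)=\frac56-\frac1{6p}\ \text{ if }\ p\equiv5\ (\operatorname{mod}6).
\end{equation}

Musta\c{t}\u{a}, Takagi, and Watanabe found formulas of this kind in several examples. In \cite[Section 3]{MTW} they asked for conditions under which there exist an integer $N$ and rational functions $R_i\in\Q(z)$ with
\begin{equation}\label{MTW}
c(f_p)=R_i(p)\qquad\text{for all large }\ p\equiv i\ (\operatorname{mod}N).
\end{equation}
They also asked when $\nu(p^e)$ is a polynomial in $p$ on residue classes, and when the modulus can be chosen independently of $e$.

Explicit formulas are known for diagonal and binomial hypersurfaces \cite{He1, He2}. The possible values for homogeneous isolated singularities are described in \cite{BS, HNWZ}. Formula \eqref{MTW} is not always true. If $f$ is a cubic form defining an elliptic curve without complex multiplication, then $c(f_p)$ equals $1$ at the ordinary primes and $1-1/p$ at the supersingular ones \cite{BS}, and the latter form an infinite set of density zero \cite{El, Se}. For an arbitrary $f$, the strongest results known to us are the estimates of Musta\c{t}\u{a} and Zhang \cite{MZ}: the difference $\operatorname{lct}(f)-c(f_p)$ is $O(1/p)$, and it is either zero or at least a fixed negative power of $p$.

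In this paper we show that the rational functions always exist, and that only the residue classes in \eqref{MTW} can fail. Given $n$ and $d$, there is one finite list of rational functions whose values at $p$ give, up to adding integers, all $F$-jumping numbers of all ideals generated in degree at most $d$ in $n$ variables, over all perfect fields of all characteristics $p$, see Theorem \ref{thm main}. A finite list exists also for the reductions of an ideal on a singular variety, see Theorem \ref{thm pairs}.

For a hypersurface we read the functions off a finite graph, which is defined in characteristic zero. This gives a topological condition for \eqref{MTW}. It is enough that $f$ have an isolated critical point whose monodromy eigenvalues are simple and different from $1$, see Theorem \ref{thm simple}. For every $f$ we show that \eqref{MTW} is equivalent to the corresponding property of $\nu(p^e)$ for a single value of $e$, and that one modulus then serves all $e$.

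For a general $f$ we do not determine which function of the list belongs to which prime. In particular, we do not prove the conjecture of \cite{MTW} that $c(f_p)=\operatorname{lct}(f)$ for infinitely many $p$.

The proof joins two known ideas. One is the congruence of \cite{MTW}, by which $\nu(p^e)$ is a root of the Bernstein--Sato polynomial modulo $p$. The other is the bound for the degrees of generators of test ideals in \cite{BMS}, which was extended to singular varieties in \cite{BSTZ} and used for varying $p$ in \cite{MZ}. We need the congruence on singular varieties and uniformly in families, and we prove it in that form.

Section \ref{sec 2} contains the facts on differential operators that we quote. In Section \ref{sec 3} we define test filtrations by means of the Cartier operator. The main theorem is stated and proved in Section \ref{sec 4} and applied to singular varieties in Section \ref{sec 5}. In Section \ref{sec 6} we construct the graph of a hypersurface, and in Section \ref{sec 7} we return to residue classes.

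\section{Preliminary facts}
\label{sec 2}

\subsection{Bernstein's equation}

\begin{thm}[\cite{K1, K2, Sa}]\label{thm B}
Let $K$ be a field of characteristic zero, and let $F,G,h$ be polynomials over $K$ in several variables, with $F,G\ne0$. Then there exist a nonzero polynomial $b\in\Z[s]$ with rational roots and a differential operator $Q(s)$, whose coefficients are polynomials over $K$ in these variables and $s$, such that
\begin{equation}\label{Bern}
b(s)\,\frac hG\,F^s\,=\,Q(s)\Big(\frac hG\,F^{s+1}\Big).
\end{equation}
\end{thm}

For $K=\C$, the polynomial ring localized at $G$ underlies a mixed Hodge module. So its $V$-filtration along $F$ is indexed by $\Q$, and each of its elements has a $b$-function with rational roots, see also \cite[Sections 1, 2]{BuMS}. The general case follows, since the coefficients of $F,G,h$ generate a field that embeds in $\C$, and since \eqref{Bern} is linear in the coefficients of $Q$.

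\subsection{Isolated critical points}

Let $n\geq2$. Let $\mc O$ and $\mc D$ be the rings of germs at $0\in\C^n$ of holomorphic functions and of differential operators. Let $\delta$ be the simple $\mc D$-module supported at the origin. Assume that $f\in\mc O$ has an isolated critical point at the origin and $f(0)=0$. Put
\[
\mc M=\mc D[s]f^s/\mc D[s]f^{s+1}.
\]
By the monodromy of $f$ we mean the monodromy on the middle cohomology of the Milnor fiber. Its characteristic polynomial is a product of cyclotomic polynomials.

\begin{thm}[\cite{Ma}]\label{thm M}
We have $(s+1)\mc M\cong\delta\otimes_\C E$, where $E$ is a finite-dimensional $\C[s]$-module. The operator $\exp(2\pi\sqrt{-1}\,s)$ on $E$ has the same characteristic polynomial as the monodromy.
\qed
\end{thm}

\begin{thm}[\cite{To}]\label{thm T}
If $1$ is not an eigenvalue of the monodromy, then $\mc O[1/f]/\mc O$ is the intersection homology module of the hypersurface $f=0$. In particular, it has no nonzero quotient supported at the origin.
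\qed
\end{thm}

\section{Test filtrations}
\label{sec 3}

\subsection{Cartier operator}

Let $k$ be a perfect field of characteristic $p>0$, and let $P=k[x_1,\dots,x_n]$. Define an additive map $C:P\to P$ by
\[
C\Big(\sum_m c_m\,x_1^{m_1}\cdots x_n^{m_n}\Big)
=\sum_{l\in\Z_{>0}^n}\big(c_{l_1p-1,\dots,l_np-1}\big)^{1/p}\,x_1^{l_1-1}\cdots x_n^{l_n-1}.
\]
We have
\begin{equation}\label{Car}
C(h^pu)=h\,C(u),\qquad C\Big(\frac{\der u}{\der x_j}\Big)=0.
\end{equation}
In particular, $C$ maps ideals onto ideals. The coefficients $c_{l_1p-1,\dots,l_np-1}$ are called $\F_p$-integrals in \cite{RV}, where the second identity is used to derive recursions in the exponents of the integrand. We use it in the following form.

\begin{lem}\label{lem St}
Let $Q$ be a polynomial over $k$ in the operators $x_j$ and $\der/\der x_j$. Then $C(u\cdot Qv)\in C(vP)$ for all $u,v\in P$.
\end{lem}

\begin{proof}
Integration by parts gives $C(u\cdot Qv)=C(v\cdot Q^*u)$, where $Q^*$ is the adjoint operator.
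\end{proof}

\begin{lem}[\cite{BMS}]\label{lem deg}
If an ideal $\fb\subset P$ is generated by polynomials of degree at most $D$, then $C^e(\fb)$ is generated by polynomials of degree at most $D/p^e$.
\end{lem}

\begin{proof}
Put $q=p^e$. The ideal $C^e(\fb)$ is generated by the polynomials $C^e(x^mu)$, where $u$ is a generator of $\fb$ and $0\leq m_j<q$. The degree of $x^mu$ is at most $D+n(q-1)$. The map $C^e$ sends a monomial of degree $w$ to zero or to a monomial of degree $(w-n(q-1))/q$.
\end{proof}

\subsection{Definition}
\label{sec def}

Fix a nonzero polynomial $G\in P$ and put
\[
\Phi(u)=C(G^{p-1}u),\qquad\text{so that}\qquad \Phi^e(u)=C^e(G^{p^e-1}u).
\]
Let $I\subset T$ be ideals of $P$ with $\Phi(I)\subset I$ and $\Phi(T)+I=T$. Then $\Phi$ maps the module $M=T/I$ onto itself.

Let $\fa=(f_1,\dots,f_r)$ be a nonzero ideal of $P$. For real $t\geq0$ define
\begin{equation}\label{Mt}
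M_t=\bigcup_{e\geq0}\Phi^e\big(\fa^{\lceil tp^e\rceil}M\big).
\end{equation}
This union is increasing, because $\fa^aM=\fa^a\Phi(M)\subset\Phi(\fa^{pa}M)$. Hence it is attained for all large $e$. We call the decreasing family $(M_t)$ a {\it test filtration}. A number $\la>0$ is a {\it jump} if $M_t\ne M_\la$ for all $t<\la$.

\begin{example}
Let $G=1$, $I=0$, $T=P$. Then $M_t$ is the test ideal $\tau(\fa^t)$, and the jumps are the $F$-jumping numbers of $\fa$. The $F$-pure threshold of $\fa$ at any of its zeros is one of them, see \cite{BMS}.
\end{example}

\subsection{Elementary properties}

The next two lemmas follow the arguments of \cite{BMS, BSTZ}.

\begin{lem}\label{lem el}
We have
\begin{align}
\label{el1}
&\Phi(M_{pt})=M_t\,,\\
\label{el2}
&M_t=\fa M_{t-1}\quad\text{for }\ t\geq r,\\
\label{el3}
&\fa^{\lceil t\rceil}M\subset M_t\subset\fa^aM\quad\text{for }\ a=\max(0,\lfloor t\rfloor-r+1).
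\end{align}
If $\la$ is a jump, then $p\la$ is a jump. If $\la>r$ is a jump, then $\la-1$ is a jump.
\end{lem}

\begin{proof}
Formula \eqref{el1} follows from \eqref{Mt}. Let $q=p^e$ and $a\geq rq$. Every monomial of degree $a$ in $f_1,\dots,f_r$ is divisible by some $f_j^q$. Hence $\fa^a=(f_1^q,\dots,f_r^q)\,\fa^{a-q}$ and $\Phi^e(\fa^aM)=\fa\,\Phi^e(\fa^{a-q}M)$. This gives \eqref{el2}. The first inclusion in \eqref{el3} is the term $e=0$ of \eqref{Mt}, and the second follows by iterating \eqref{el2}.

If $M_t=M_{p\la}$ with $t<p\la$, then $M_{t/p}=M_\la$ by \eqref{el1}. If $\la>r$ and $M_t=M_{\la-1}$ with $t<\la-1$, then we may assume that $t\geq r-1$, and $M_{t+1}=M_\la$ by \eqref{el2}. This proves the statements on jumps.
\end{proof}

\begin{lem}\label{lem L}
Let $G,f_1,\dots,f_r$ have degree at most $d$. Then $M$ is generated by the classes of polynomials of degree at most $d$, and the number of jumps in $(0,r]$ is at most
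\[
L=\binom{n+(r+1)d}{n}.
\]
\end{lem}

\begin{proof}
Let $T$ be generated in degree at most $D$, and put $q=p^e$. By Lemma \ref{lem deg}, the module $M=\Phi^e(M)$ is generated in degree at most $((q-1)d+D)/q$. This is less than $d+1$ for large $e$.

For $t\leq r$ the same lemma shows that $M_t$ is generated in degree at most $((q-1)d+rqd+d)/q=(r+1)d$. So these modules are determined by their intersections with one vector space of dimension at most $L$. Jumps $\la_1<\la_2<\cdots$ give a strictly decreasing chain $M_0\supset M_{\la_1}\supset M_{\la_2}\supset\cdots$, which proves the bound.
\end{proof}

\section{Finiteness of the list of formulas}
\label{sec 4}

\subsection{Main theorem}

\begin{thm}\label{thm main}
For any positive integers $n,d$ there is a finite set $\mc R(n,d)\subset\Q(z)$ with the following property. Let $k$ be a perfect field of any characteristic $p>0$, and let $\fa\subset k[x_1,\dots,x_n]$ be a nonzero ideal generated by polynomials of degree at most $d$. Then every $F$-jumping number $\la$ of $\fa$ has the form
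\begin{equation}\label{main}
\la=R(p)+m,\qquad R\in\mc R(n,d),\quad m\in\Z_{\geq0}.
\end{equation}
If $\la\leq\binom{n+d}{n}$, then one can take $m=0$. The same is true for the jumps of every test filtration \eqref{Mt} with $\deg G\leq d$.
\end{thm}

The theorem is proved in Sections \ref{sec rec}--\ref{sec pf}. There we put $r=\binom{n+d}{n}$. We may assume that $\fa=(f_1,\dots,f_r)$ with $\deg f_j\leq d$, some of the $f_j$ being possibly zero.

\begin{rem}
An $F$-pure threshold in $n$ variables is at most $n$, so it equals $R(p)$ for some $R\in\mc R(n,d)$.
\end{rem}

\begin{rem}
Let $f$ be as in \eqref{fpt}. A function of the list which gives $c(f_p)$ for infinitely many $p$ takes the value $\operatorname{lct}(f)$ at infinity. Hence for large $p$ either $c(f_p)=\operatorname{lct}(f)$ or
\[
\operatorname{lct}(f)-c(f_p)=\gamma\,p^{-j}\,\big(1+O(1/p)\big),
\]
where $(\gamma,j)\in\Q^\times\times\Z_{>0}$ belongs to a finite set. This sharpens both estimates of \cite{MZ} for $c(f_p)$.
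\end{rem}

\subsection{Bernstein's recursion modulo $p$}
\label{sec rec}

For $G=h=1$ and a fixed ideal defined over $\Z$, the next lemma is the congruence of \cite{MTW}. The passage from $\fa$ to the polynomial $\sum y_jf_j$ is taken from \cite{Mu}.

\begin{lem}\label{lem rec}
There exist an integer $p_0$ and a finite set $\mc B\subset\Q$, depending only on $n,d$, with the following property. Let $p>p_0$, let $G,h\in P$ have degree at most $d$, $G\ne0$, and let $a\in\Z_{\geq0}$. If
\begin{equation}\label{ne}
C(G^{p-1}h\,\fa^a)\ne C(G^{p-1}h\,\fa^{a+1}),
\end{equation}
then $a\equiv-\beta\ (\operatorname{mod}p)$ for some $\beta\in\mc B$.
\end{lem}

\begin{proof}
The coefficients of $G,h,f_1,\dots,f_r$ define a $k$-point of an affine space over $\Z$ which depends only on $n,d$. Let $\operatorname{Spec}A$ be an integral closed subscheme of that space. By Noetherian induction, it is enough to find $p_0$ and $\mc B$ for the points of some nonempty open subset of $\operatorname{Spec}A$.

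Regard $G,h,f_j$ as polynomials over $A$, and put $F=y_1f_1+\dots+y_rf_r$, where $y_1,\dots,y_r$ are new variables. If $A$ has positive characteristic, we take $p_0$ to be that characteristic. If $G=0$ or $F=0$, there are no points to consider. In the remaining case we apply Theorem \ref{thm B} over the fraction field of $A$. After inverting one element of $A$ we may assume that
\[
Q(s)=\sum_{\mu,\rho\in\Z_{\geq0}^r}Q_{\mu\rho}(s)\,y^\mu\,\der_y^{\,\rho},
\]
where the $Q_{\mu\rho}(s)$ are polynomials over $A$ in $s$, $x_j$, $\der/\der x_j$.

Put $s=a$ in \eqref{Bern}. Take the coefficient of $y^\kappa$, where $\kappa\in\Z_{\geq0}^r$ and $|\kappa|=a$, and cancel the integer $a!/\kappa!$. This is allowed since $A$ is a domain of characteristic zero. We obtain the identity
\begin{equation}\label{rec}
b(a)\,\frac{hf^\kappa}{G}\,=\sum_{\mu\leq\kappa,\ |\rho|=|\mu|+1}
(a+1)\,\frac{\kappa!}{(\kappa-\mu)!}\ Q_{\mu\rho}(a)\Big(\frac{hf^{\kappa-\mu+\rho}}{G}\Big)
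\end{equation}
in $A[x,1/G]$. Its numerical coefficients are integers, and $|\kappa-\mu+\rho|=a+1$.

Now specialize along $A\to k$ and multiply by $G^p$. In characteristic $p$ this factor commutes with $Q_{\mu\rho}(a)$. Hence $b(a)\,G^{p-1}hf^\kappa$ is a sum of terms $Q'v$, where $Q'$ is an operator as in Lemma \ref{lem St} and $v\in G^{p-1}h\,\fa^{a+1}$. If $p$ does not divide $b(a)$, that lemma gives
\[
C(u\,G^{p-1}hf^\kappa)\in C(G^{p-1}h\,\fa^{a+1})
\]
for all $u\in P$ and all $\kappa$ with $|\kappa|=a$. This contradicts \eqref{ne}. So $p$ divides $b(a)$. It remains to let $\mc B$ consist of the negatives of the roots of $b$, and to take $p_0$ larger than the absolute value of the leading coefficient of $b$.
\end{proof}

\subsection{Successor of a jump}

Let $\la\in(0,r]$ be a jump. If $p\la\leq r$, put $\la'=p\la$. Otherwise let $\la'$ be the number in $(r-1,r]$ that differs from $p\la$ by an integer. By Lemma \ref{lem el}, the number $\la'$ is again a jump in $(0,r]$.

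\begin{lem}\label{lem suc}
There is a finite set $\mc L\subset\Q[z]$ of polynomials of degree at most one, depending only on $n,d$, such that
\[
p\la-\la'=\ell(p)\qquad\text{for some }\ \ell\in\mc L.
\]
\end{lem}

\begin{proof}
Put $a_1=\lceil p\la\rceil$ and $a_0=\max(0,a_1-r)$. Then $p\la-\la'$ is an integer in $[a_0,a_1-1]$, and $a_1\leq rp$. Hence finitely many constant polynomials cover all the primes $p\leq p_0$.

Let $p>p_0$. Choose $t<\la$ with $pt\geq a_1-1$. By \eqref{el1} and \eqref{el3},
\[
\Phi(\fa^{a_1}M)\subset M_\la\subsetneq M_t\subset\Phi(\fa^{a_0}M).
\]
So $\Phi(\fa^aM)\ne\Phi(\fa^{a+1}M)$ for some integer $a\in[a_0,a_1-1]$. By Lemma \ref{lem L}, the module $M$ is generated by the classes of polynomials $h$ of degree at most $d$, and \eqref{ne} holds for one of them. By Lemma \ref{lem rec}, we have $a\equiv-\beta\ (\operatorname{mod}p)$ with $\beta\in\mc B$.

Let $N$ be a common denominator of the elements of $\mc B$. Then $N(a+\beta)=jp$ for an integer $j$, and $|j|\leq N(r+|\beta|)$ because $0\leq a<rp$. Thus
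\[
p\la-\la'=\frac jN\,p-\beta+m
\]
for an integer $m$ with $|m|<r$. There are finitely many such triples $(j,\beta,m)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}
\label{sec pf}

By Lemma \ref{lem el} we may assume that $\la\leq r$. Put $\la_1=\la$ and $\la_{e+1}=\la_e'$. By Lemma \ref{lem L}, there are integers $u\geq0$, $v\geq1$ with $u+v\leq L$ and $\la_{u+1}=\la_{u+v+1}$. By Lemma \ref{lem suc}, we have $p\la_e-\la_{e+1}=\ell_e(p)$ with $\ell_e\in\mc L$. Solving these equations for $e=1,\dots,u+v$ gives $\la=R(p)$, where
\begin{equation}\label{R}
R(z)=\sum_{e=1}^{u}\frac{\ell_e(z)}{z^e}\,+\,\frac{z^v}{z^v-1}\sum_{e=u+1}^{u+v}\frac{\ell_e(z)}{z^e}\,.
\end{equation}
The number $L$ and the set $\mc L$ depend only on $n,d$. We take for $\mc R(n,d)$ the finite set of all functions \eqref{R} with $u+v\leq L$ and $\ell_e\in\mc L$.
\qed

\section{Singular varieties}
\label{sec 5}

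Let $X$ be a geometrically irreducible normal variety over a number field $K$. Let $\Delta$ be an effective $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier, and let $\fa$ be a nonzero ideal sheaf. Choose a model of these data over a ring of $S$-integers of $K$. For almost all primes $v$ of $K$ we have the test ideals $\tau(X_v,\Delta_v,\fa_v^t)$ of the reduction and their $F$-jumping numbers.

\begin{thm}\label{thm pairs}
There is a finite set $\mc R\subset\Q(z)$ such that for almost all $v$ every $F$-jumping number of $(X_v,\Delta_v,\fa_v)$ equals $R(p)+m$, where $p$ is the residue characteristic of $v$, $R\in\mc R$, and $m\in\Z_{\geq0}$.
\end{thm}

We use three standard facts about a normal affine variety $Y$ over a perfect field of characteristic $p$, its canonical module $\om_Y$, and the Frobenius trace $\operatorname{Tr}:\om_Y\to\om_Y$.

\begin{enumerate}
\item[(a)] The test module $\tau(\om_Y)\subset\om_Y$ satisfies $\operatorname{Tr}(\tau(\om_Y))=\tau(\om_Y)$, and
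\[
\tau(\om_Y,\fa^t)=\sum_{e\geq0}\operatorname{Tr}^e\big(\fa^{\lceil tp^e\rceil}\tau(\om_Y)\big),
\]
see \cite{ST2}.

\item[(b)] Let $(Z,\Gamma)$ be a normal affine pair and $\pi:Y\to Z$ a finite surjective separable map such that $\pi^*(K_Z+\Gamma)$ is a principal divisor. Then $\tau(Z,\Gamma,\fa^t)$ is the image of $\tau(\om_Y,(\fa\mc O_Y)^t)$ under an $\mc O_Z$-linear map which does not depend on $t$, see \cite{ST1, ST2}.

\item[(c)] Let $Y\subset\mathbb A^n$ be closed of codimension $c$, with ideal $I_Y$, and let $g_1,\dots,g_c\in I_Y$ be a regular sequence. Put $I=(g_1,\dots,g_c)$ and $G=g_1\cdots g_c$. Then duality identifies $\om_Y$ with $(I:I_Y)/I$, and $\operatorname{Tr}$ with the map $u\mapsto C(G^{p-1}u)$, cf.\ \cite{Fe}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm pairs}]
A jumping number of $X_v$ is a jumping number of some member of any finite open cover. So we may assume that $X$ is affine and that $j(K_X+\Delta)$ is the divisor of a rational function for some $j\geq1$. Let $Y$ be the normalization of $X$ in a field obtained by adjoining a $j$-th root of that function. A finite extension of the residue field does not change the jumping numbers. Hence we may enlarge $K$ and assume that $Y$ is geometrically irreducible.

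The pull-back of $K_X+\Delta$ to $Y$ is principal. For almost all $v$, fact (b) applies to $Y_v\to X_v$. Thus every $F$-jumping number of $(X_v,\Delta_v,\fa_v)$ is a jump of the family $\tau(\om_{Y_v},(\fa\mc O_{Y_v})^t)$.

Choose over $K$ a closed embedding $Y\subset\mathbb A^n$, a regular sequence as in (c), and polynomials $f_1,\dots,f_r$ generating $\fa\mc O_Y$. These choices keep their properties modulo almost all $v$. By (a) and (c), our family is the test filtration \eqref{Mt} with $M=\tau(\om_{Y_v})$. The degrees of $G,f_1,\dots,f_r$ are bounded independently of $v$, so Theorem \ref{thm main} applies.
\end{proof}

\section{The graph of a hypersurface}
\label{sec 6}

\subsection{Definition}

Let $f\in\Z[x_1,\dots,x_n]$ be nonzero with $f(0)=0$. Let $O$ be the local ring of $\Q[x_1,\dots,x_n]$ at the origin, and $D$ the ring of differential operators with coefficients in $O$. Let $b_f(s)$ be the local Bernstein--Sato polynomial, that is, the monic polynomial of least degree with $b_f(s)f^s\in D[s]f^{s+1}$. Its roots are rational.

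Let $\J(t)\subset O$ be the multiplier ideal of $f^t$, and let $\mc A$ be the finite set of its jumping numbers in $(0,1]$. These numbers are rational, the smallest is $\operatorname{lct}(f)$, and the largest is $1$. We have $\J(0)=O$ and $\J(1)=fO$. For $\al\in\mc A$ denote by $\J^-(\al)$ the ideal $\J(t)$ with $t$ slightly less than $\al$.

Let $N$ be a common denominator of the elements of $\mc A$ and of the roots of $b_f$. For $i\in(\Z/N)^\times$ define a directed graph $\Gamma_i$ with the set of vertices $\mc A$. It has an edge $\al\xrightarrow{\beta}\al'$, labeled by $\beta\in\Q$, whenever
\begin{equation}\label{edge}
\beta\equiv i\al\ (\operatorname{mod}\Z)\qquad\text{and}\qquad
D\cdot\J^-(\al')f^{-\beta}\ne D\cdot\J(\al')f^{-\beta}.
\end{equation}
Both modules in \eqref{edge} lie between $Df^{1-\beta}$ and $Df^{-\beta}$. Hence $b_f(-\beta)=0$ for every label $\beta$, and the graph is finite.

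\begin{thm}\label{thm graph}
Let $p\equiv i\ (\operatorname{mod}N)$ be large. Then every $F$-jumping number $\la\in(0,1]$ of $f_p$ at the origin has the base $p$ expansion
\begin{equation}\label{path}
\la=\sum_{e=1}^\infty\frac{\al_e\,p-\beta_e}{p^e}
\end{equation}
for some path $\al_1\xrightarrow{\beta_1}\al_2\xrightarrow{\beta_2}\cdots$ in $\Gamma_i$. Every vertex occurs as $\al_1$ for some $\la$, and $\al_1=\operatorname{lct}(f)$ for $\la=c(f_p)$. The paths are eventually periodic, and only finitely many of them occur as $p$ varies.
\end{thm}

\subsection{Auxiliary statements}

From now on ideals of $\F_p[x_1,\dots,x_n]$ are localized at the origin. The operator $C$ commutes with localization, by the rule $C(u/g)=C(g^{p-1}u)/g$. We write $\tau(t)$ for $\tau(f_p^t)$. This ideal is right continuous in $t$, see \cite{BMS}. For an ideal $J\subset O$ we denote by $J_p$ the reduction of $J\cap\Z[x_1,\dots,x_n]$.

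\begin{thm}[\cite{HY}]\label{thm HY}
For each rational $t\geq0$ we have $\tau(t)=\J(t)_p$ for all large $p$.
\qed
\end{thm}

\begin{lem}\label{lem tr}
Fix $\beta\in\Q$ and ideals $J'\subset J$ of $O$. The following statements hold for all large $p$ and all $a\in\Z_{\geq0}$.
\begin{enumerate}
\item[(i)] If $b_f(a)\not\equiv0\ (\operatorname{mod}p)$, then $C((f_p^a))=C((f_p^{a+1}))$.
\item[(ii)] If $D\cdot Jf^{-\beta}=D\cdot J'f^{-\beta}$ and $a\equiv-\beta\ (\operatorname{mod}p)$, then $C(f_p^aJ_p)=C(f_p^aJ'_p)$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (ii). For each of the finitely many generators $h$ of $J\cap\Z[x]$ there is a relation
\[
g\,hf^{-\beta}=\sum_jQ_j(h_jf^{-\beta}),
\]
where $g\in\Z[x]$, $g(0)\ne0$, $h_j\in J'\cap\Z[x]$, and the operators $Q_j$ have coefficients in $\Z[x]$. The expression $f^{-s}Q_j(h_jf^s)$ is a polynomial in $s$ over $\Z[x,1/f]$. So for large $p$ its values at $s=-\beta$ and $s=a$ agree modulo $p$, and
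\[
g\,hf_p^a=\sum_jQ_j(h_jf_p^a).
\]
Multiply this by $g^{p-1}u$, where $u$ is any polynomial, and apply Lemma \ref{lem St}. We obtain $g\,C(uhf_p^a)\in C(f_p^aJ'_p)$. For large $p$ the polynomial $g$ is invertible at the origin, and (ii) follows.

Part (i) follows in the same way from a relation $g\,b_f(s)f^s=Q(s)f^{s+1}$ at $s=a$.
\end{proof}

\subsection{Proof of Theorem \ref{thm graph}}

Put $\epsilon=1/(2N)$. By Theorem \ref{thm HY}, for large $p$ and all $\al\in\mc A$ we have
\[
\tau(\al-\epsilon)=\J^-(\al)_p\ne\J(\al)_p=\tau(\al).
\]
Hence every jump $\la\in(0,1]$ of $\tau$ lies in one of the disjoint intervals $(\al-\epsilon,\al]$, and each of these intervals contains a jump.

Let $\la\in(\al-\epsilon,\al]$ be a jump. Put $a=\lceil p\la\rceil-1$ and $\la'=p\la-a\in(0,1]$. By \eqref{el1} and \eqref{el2} with $r=1$, we have $\tau((a+t)/p)=C(f_p^a\tau(t))$ for $t\geq0$. Therefore
\[
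C(f_p^a\tau(t))\ne C(f_p^a\tau(\la'))\qquad\text{for }\ 0\leq t<\la'.
\]
So $\la'$ is a jump, say $\la'\in(\al'-\epsilon,\al']$. Taking $t=\al'-\epsilon$ and using $\tau(\al')\subset\tau(\la')$, we get
\begin{equation}\label{drop}
C\big(f_p^a\,\J^-(\al')_p\big)\ne C\big(f_p^a\,\J(\al')_p\big).
\end{equation}

Both ideals in \eqref{drop} lie between $C((f_p^{a+1}))$ and $C((f_p^a))$. By Lemma \ref{lem tr}(i), we have $a=jp/N-\beta$ for an integer $j$ and a root $-\beta$ of $b_f$. For large $p$,
\[
|j/N-\al|\leq|\la-\al|+(1+|\beta|)/p<1/N.
\]
Hence $j/N=\al$. So $a=\al p-\beta$, and $\beta\equiv i\al\ (\operatorname{mod}\Z)$.

There are finitely many pairs $(\beta,\al')$, so for large $p$ we may apply Lemma \ref{lem tr}(ii) to all of them. Then \eqref{drop} shows that $\al\xrightarrow{\beta}\al'$ is an edge of $\Gamma_i$, and
\begin{equation}\label{step}
\la=(\al p-\beta+\la')/p.
\end{equation}
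Iterating \eqref{step} we obtain \eqref{path}. The edge and the number $\la'$ are determined by $\la$, and Lemma \ref{lem L} bounds the number of jumps independently of $p$. So the preperiod and the period of the path are bounded.
\qed

\section{Residue classes}
\label{sec 7}

\subsection{Simple monodromy}

\begin{thm}\label{thm simple}
Let $n\geq2$, and let $f$ have an isolated critical point at the origin. Assume that $1$ is not an eigenvalue of the monodromy, and that for every $\al\in\mc A$ the eigenvalue $\exp(2\pi\sqrt{-1}\,\al)$ has algebraic multiplicity at most one.

Then there are functions $R_{\al,i}\in\Q(z)$ such that for all large $p\equiv i\ (\operatorname{mod}N)$ the $F$-jumping numbers of $f_p$ at the origin in $(0,1]$ are exactly the numbers $R_{\al,i}(p)$, $\al\in\mc A$. In particular, formula \eqref{MTW} holds.
\end{thm}

\begin{proof}
We show that at most one edge leaves each vertex of $\Gamma_i$. The extension $O\subset\mc O$ is faithfully flat, so the inequality in \eqref{edge} can be tested with $\mc D$ in place of $D$.

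For a fixed $\beta$, the modules $\mc D\cdot\J(t)f^{-\beta}$, $0\leq t\leq1$, form a chain from $\mc Df^{-\beta}$ to $\mc Df^{1-\beta}$. So the number of edges with label $\beta$ leaving a given vertex is at most the length of $\mc Df^{-\beta}/\mc Df^{1-\beta}$. The substitution $s=-\beta$ makes this module a quotient of $\mc M/(s+\beta)\mc M$. If $\beta\ne1$, then Theorem \ref{thm M} gives
\begin{equation}\label{len}
\mc M/(s+\beta)\mc M\,\cong\,\delta\otimes E/(s+\beta)E.
\end{equation}

Let $\al<1$. Then the numbers $\beta\equiv i\al\ (\operatorname{mod}\Z)$ are not integers. The sum of the lengths of the modules \eqref{len} over these $\beta$ is at most the multiplicity of the eigenvalue $\exp(-2\pi\sqrt{-1}\,i\al)$. This root of unity is conjugate over $\Q$ to $\exp(2\pi\sqrt{-1}\,\al)$, so the multiplicity is at most one.

Let $\al=1$. Then $\beta$ is an integer. Since $1$ is not an eigenvalue of the monodromy, formula \eqref{len} leaves only $\beta=1$. For $t<1$ the multiplier ideal of $f^t$ is trivial on a punctured neighborhood of the origin, where $f=0$ is smooth. Hence the quotient of $\mc O[1/f]$ by $\mc D\cdot\J(t)f^{-1}$ is supported at the origin. It is zero by Theorem \ref{thm T}. So the only possible edge is the loop $1\xrightarrow{1}1$.

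By Theorem \ref{thm graph}, exactly one infinite path starts at each vertex $\al$, and the sums \eqref{path} over these paths are exactly the $F$-jumping numbers in $(0,1]$. The path depends only on $\al,i$ and is eventually periodic. Its sum is the value at $p$ of a function $R_{\al,i}$ of the form \eqref{R}.
\end{proof}

\begin{rem}
The theorem applies to every plane branch with one Puiseux pair. It applies also to $f=x_1^{d_1}+\dots+x_n^{d_n}+g$, where the integers $d_j\geq2$ are pairwise coprime and $g$ is any integer combination of monomials $x^m$ with $\sum m_j/d_j>1$. In that case the eigenvalues are the products $\zeta_1\cdots\zeta_n$ with $\zeta_j^{d_j}=1$, $\zeta_j\ne1$. They are distinct and different from $1$.
\end{rem}

\begin{example}
For the cusp we have $\mc A=\{5/6,1\}$. Formula \eqref{cusp} corresponds to the loop at $5/6$ with label $5/6$ in $\Gamma_1$, and to the path
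\[
5/6\xrightarrow{\,7/6\,}1\xrightarrow{\,1\,}1\xrightarrow{\,1\,}\cdots
\]
in $\Gamma_5$. For $f=x^5+y^4+x^3y^2$ and $p\equiv19\ (\operatorname{mod}20)$, the value
\[
c(f_p)=\frac{9p-11}{20(p-1)}
\]
computed in \cite{MTW} corresponds to a loop at $9/20$ with label $11/20$.
\end{example}

\subsection{One modulus for all $e$}

Now let $f$ be any polynomial as in Section \ref{sec 6}.

\begin{prop}\label{prop e}
There is an integer $e_0$, depending on $f$, such that the following conditions are equivalent for every positive multiple $N'$ of $N$.
\begin{enumerate}
\item[(i)] On the large primes of each residue class modulo $N'$, the threshold $c(f_p)$ is a rational function of $p$.
\item[(ii)] On the large primes of each such class, $\nu(p^{e_0})$ is a polynomial in $p$.
\item[(iii)] On the large primes of each such class, $\nu(p^e)$ is a polynomial in $p$ for every $e\geq1$.
\end{enumerate}
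\end{prop}

\begin{proof}
Let $\sigma(p)=(\al_e,\beta_e)_{e\geq1}$ be the path of $c(f_p)$. By Theorem \ref{thm graph}, finitely many sequences occur. Choose $e_0$ so that they are distinguished by their first $e_0$ terms. We have $\nu(p^e)=\lceil p^ec(f_p)\rceil-1$ by \cite{MTW}, that is,
\begin{equation}\label{nu}
\nu(p^e)=\sum_{j=1}^e(\al_j\,p-\beta_j)\,p^{e-j}.
\end{equation}
If $\sigma(p)$ is eventually constant on each class, then all three conditions hold by \eqref{path} and \eqref{nu}. Also (iii) implies (ii).

Assume (i) or (ii), and let $\sigma,\sigma'$ each occur for infinitely many primes of one class. Then for all large primes $p$ of that class the numbers $\al_ep-\beta_e$ of both sequences are integers in $[1,p-1]$. Under (i), the two sums \eqref{path} are the same rational function of $p$. Under (ii), the two sums \eqref{nu} with $e=e_0$ are the same polynomial.

In either case, the uniqueness of base $p$ expansions with nonzero digits shows that the first $e_0$ digits agree for all large $p$ in the class. So the first $e_0$ terms of $\sigma$ and $\sigma'$ agree, and $\sigma=\sigma'$.
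\end{proof}

\end{document}
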